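\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\NP}{\textsf{NP}}
\newcommand{\Pclass}{\textsf{P}}
\newcommand{\MaxCSP}{\textsc{Max CSP}}
\newcommand{\MaxPartCSP}{\textsc{Max PartCSP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\code}{code}
\DeclareMathOperator{\odd}{odd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
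\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Undecidability of Approximation Resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Austrin and Khot characterized approximation resistance for even $k$-partite CSPs by an infinite sequence of decidable conditions, and asked whether this leads to a decision procedure. We prove that it does not. Their condition is $\Pi^0_1$-complete, and unless $\Pclass=\NP$ no algorithm decides whether a Boolean predicate is approximation resistant, either on $k$-partite or on general instances. We also show that the partite, strong and ordinary notions of resistance are all different unless $\Pclass=\NP$. The proofs do not use the Unique Games Conjecture.
\end{abstract}

\section{Introduction}

A predicate $P:\bits^k\to\{0,1\}$ defines a constraint satisfaction problem $\MaxCSP(P)$. Each constraint applies $P$ to $k$ distinct variables, some of them negated, and the \emph{value} of an assignment is the fraction of constraints that it satisfies. A random assignment has expected value $\hat P(\emptyset)=|P^{-1}(1)|/2^k$. Semidefinite programming (SDP) gives a better approximation ratio than this when $k=2$ \cite{GW95}. For \textsc{Max 3-Sat} and \textsc{Max 3-Lin}, H{\aa}stad \cite{Has01} proved that any constant improvement is \NP-hard. Predicates of the second kind are called \emph{approximation resistant}, and one would like to recognize them from their truth tables.

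This can be done for $k=3$ \cite{Has01,Zwi98}, and Hast \cite{Hast05} settled most cases with $k=4$. For general $k$, Austrin and Mossel \cite{AM09} showed under the Unique Games Conjecture (UGC) \cite{Kho02} that $P$ is resistant whenever $P^{-1}(1)$ supports an unbiased pairwise independent distribution. Chan \cite{Cha16} removed the UGC when that distribution is uniform on a subgroup. Raghavendra \cite{Rag08} showed under the UGC that one SDP gives the best ratio for every CSP, and Raghavendra and Steurer \cite{RS09} showed how to compute this ratio to any given precision. No finite precision, however, certifies that the ratio \emph{equals} $\hat P(\emptyset)$.

The first explicit necessary and sufficient condition is due to Austrin and Khot \cite{AK13}. It applies to \emph{even} predicates, those with $P(-x)=P(x)$, and to the problem $\MaxPartCSP(P)$, in which the variables form $k$ layers and the $i$'th argument of each constraint lies in layer $i$. Khot, Tulsiani and Worah \cite{KTW14} extended it to all predicates. On general instances they characterized \emph{strong} resistance, where it is hard to deviate from $\hat P(\emptyset)$ in either direction. They later announced that strong and ordinary resistance coincide, but withdrew the claim \cite{KTW13}. Both characterizations assume the UGC, a proof of which has recently been announced \cite{Ope26}. Whether they are decidable was left open in \cite{AK13,KTW14}, and the question is raised again by Potechin \cite{Pot19}.

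\subsection{Our Contribution}

We answer this question in the negative. We first recall the condition of \cite{AK13}. The \emph{correlation matrix} of a distribution $\mu$ on $\bits^k$ has entries $\rho_{ij}=\E_\mu[x_ix_j]$. Let $\C(P)$ be the polytope of correlation matrices of distributions on $P^{-1}(1)$. For a loopless multigraph $G$ with vertices in $[k]$, let $\rho(G)$ be the product of $\rho_{ij}$ over the edges $ij$ of $G$.

\begin{definition}[\cite{AK13}]
A distribution $\Lambda$ on $\C(P)$ is \emph{$m$-vanishing} if $\E_{\rho\sim\Lambda}[\rho(G)]=0$ whenever $G$ has at most $m$ edges, all degrees of $G$ are odd, and the vertex set $S\neq\emptyset$ of $G$ has Fourier coefficient $\hat P(S)\ne0$. An even predicate satisfies the \emph{Austrin--Khot condition} if it has an $m$-vanishing distribution for every $m$.
\end{definition}

The main theorem of \cite{AK13} states that, under the UGC, this condition is equivalent to approximation resistance of $\MaxPartCSP(P)$. Given $P$ and $m$, the existence of an $m$-vanishing distribution is decidable \cite[Proposition 3.1]{AK13}, and Austrin and Khot suggested that an explicitly bounded $m$ might suffice. Our main theorem shows that both sides of their equivalence can express Wang's tiling problem. It covers general instances as well, and it has no complexity assumption.

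\begin{theorem}\label{thm:main}
There is an algorithm that takes a finite set $\T$ of Wang tiles and outputs an even predicate $P_\T$ with the following properties.
\begin{enumerate}
\item If $\T$ tiles the plane, then $P_\T$ satisfies the Austrin--Khot condition and $\MaxPartCSP(P_\T)$ is approximation resistant.
\item If $\T$ does not tile the plane, then $P_\T$ violates the Austrin--Khot condition and $\MaxCSP(P_\T)$ is approximable, on all instances, with a ratio greater than $\hat P_\T(\emptyset)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:undecidable}
The Austrin--Khot condition is $\Pi^0_1$-complete, and the condition of Khot, Tulsiani and Worah is undecidable. If $\Pclass\ne\NP$, then ordinary, strong and partite approximation resistance are all undecidable, already for even predicates.
\end{corollary}

The assumption $\Pclass\ne\NP$ cannot be dropped, since otherwise every non-constant predicate is trivially resistant.

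Austrin and Khot considered it possible, though unlikely, that the smallest advantage over $\hat P(\emptyset)$ among approximable predicates of arity $k$ decays faster than any computable function. We show that it does, and that the necessary $m$ grows equally fast. Khot, Tulsiani and Worah asked whether vanishing distributions with boundedly many atoms suffice. We show that finitely many atoms do not.

\begin{theorem}\label{thm:rates}
\begin{enumerate}
\item Let $f$ be a computable function on the positive integers, with positive integer values. For all sufficiently large $k$ there is an even predicate $P$ of arity at most $k$ that is approximable and violates the Austrin--Khot condition, although $P$ has an $f(k)$-vanishing distribution and $\MaxPartCSP(P)$ is \NP-hard to approximate within $\hat P(\emptyset)+1/f(k)$.
\item Some even predicate satisfies the Austrin--Khot condition but has no finitely supported distribution that is $m$-vanishing for all $m$, or that vanishes in the sense of \cite{KTW14}.
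\end{enumerate}
\end{theorem}

Finally, one step of the construction separates the three notions of resistance. In particular the equivalence withdrawn in \cite{KTW13} is false unless $\Pclass=\NP$, and partiteness cannot be removed from the theorem of \cite{AK13}.

\begin{theorem}\label{thm:separation}
Assume $\Pclass\neq\NP$. There is an even predicate of arity $40$ that is approximation resistant but not strongly so. There is an even predicate of arity $50$ that is strongly approximation resistant but not resistant on partite instances.
\end{theorem}

\subsection{Proof Ideas}

\paragraph{Tilings as marginals.}
We write a row of tiles as the digits of a real number. Shifting the row is then a piecewise affine map, and tilings correspond to distributions on a finite union of polytopes in $\R^7$ whose seven marginals are symmetric. Symmetry means that odd moments vanish, which is the kind of statement that the Austrin--Khot condition makes. Digit encodings are classical in the study of undecidable dynamics \cite{Moo90}. Kari \cite{Kar96} linked tilings with piecewise affine maps, and Wang and Navascu\'es \cite{WN17} used tilings for a different marginal problem.

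\paragraph{The predicate.}
The main obstacle is that one predicate determines both the polytope $\C(P)$ and the Fourier coefficients, whereas we need to design them separately. We therefore first construct a relation $R$ to be satisfied and a quartic form $Q$ to be maximized, as in the notion of usefulness of Austrin and H{\aa}stad \cite{AH13}. We then merge them into one predicate whose quartic part is a multiple of $Q$. Its quadratic part is nonnegative on accepted inputs, and is zero there only if $R$ holds. The predicate of \cite{GLST98} hides an equality constraint in a similar way, and Potechin \cite{Pot19} restricts the solutions of threshold functions by a related device.

\paragraph{Algorithm.}
We project the SDP vectors on one Gaussian direction and apply an odd function $\psi$, following Feige and Langberg \cite{FL06}. Scaling $\psi$ down isolates the lowest Fourier level that contributes, as in \cite{CW04,Hast05}. If level two gives no advantage then $R$ holds, and if level four gives none either then a tiling exists. Compactness, which also underlies \cite{KTW14}, makes the advantage uniform.

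\paragraph{Hardness.}
The coordinates of $P_\T$ come in pairs, which are either \emph{visible} or \emph{hidden}. Given a tiling, we query long codes so that each monomial of $P_\T$ in visible coordinates has mean exactly zero under \emph{every} assignment. Each hidden pair is queried as in H{\aa}stad's test for \textsc{Max 3-Lin} \cite{Has01}, and his analysis handles all other monomials. This is why we need neither unique games nor an invariance principle.

\subsection{Discussion}

\paragraph{On better characterizations.}
Corollary~\ref{cor:undecidable} shows that the logical form of the Austrin--Khot condition, one universal quantifier followed by a decidable test, is the simplest possible. It also shows that the even partite case is universal: any property of predicates whose failure is recursively enumerable can be computably translated into it. Our predicates $P_\T$ have very large arity, so we say nothing about small arities or about special classes such as threshold functions.

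\paragraph{On the separations.}
The first predicate of Theorem~\ref{thm:separation} is resistant because its one surviving monomial can only lower the value. This is a quartic analogue of the $\{i,j\}$-negativity condition of \cite{AH13}. The second is resistant because two monomials cancel when the variables are permuted. Symmetrizing over permutations is also central in \cite{Pot19}, which treats a predicate that is not even and assumes the UGC.

\subsection{Outline}

Section~\ref{sec:notation} contains definitions and the known results that we use. Section~\ref{sec:marginals} turns tilings into moment inequalities, and Section~\ref{sec:predicate} constructs $P_\T$. The algorithm is in Section~\ref{sec:algorithm} and the hardness result in Section~\ref{sec:hardness}. Section~\ref{sec:proofs} deduces the statements above.

\section{Notation and definitions}\label{sec:notation}

We identify a function $F:\bits^k\to\R$ with its multilinear polynomial $\sum_S\hat F(S)\chi_S$, and write $F^{=j}$ for the homogeneous part of degree $j$. For a set $R$ of Boolean strings, $\C(R)$ is the set of correlation matrices of distributions on $R$. Distributions are Borel probability measures. On a compact metric space, every sequence of them has a weakly convergent subsequence.

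\subsection{Max-CSP and its SDP relaxation}

The value of an instance is the largest value of an assignment. We call $P$, or $\MaxCSP(P)$, \emph{approximation resistant} if for every $\epsilon>0$ it is \NP-hard to distinguish instances of value at least $1-\epsilon$ from instances of value at most $\hat P(\emptyset)+\epsilon$. \emph{Strong} resistance requires in the second case that every assignment has value within $\epsilon$ of $\hat P(\emptyset)$. \emph{Partite} resistance is resistance of $\MaxPartCSP(P)$.

In a partite instance, the $2^k$ assignments obtained from a given one by negating whole layers have average value $\hat P(\emptyset)$. So if no value exceeds $\hat P(\emptyset)+\epsilon$, none is below $\hat P(\emptyset)-2^k\epsilon$. Hence partite resistance implies strong resistance, which implies ordinary resistance.

We call $P$ \emph{approximable} if a randomized polynomial time algorithm achieves in expectation a constant ratio greater than $\hat P(\emptyset)$, and the distinguishing problem above is in \Pclass{} for some small $\epsilon>0$. If $\Pclass\ne\NP$, an approximable predicate is not resistant in any of the three senses.

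A solution of the \emph{basic SDP} has a unit vector $\mathbf v_a$ for each variable $x_a$, and a distribution $\mu_C$ on $\bits^k$ for each constraint $C=P(b_1x_{a_1},\dots,b_kx_{a_k})$. The correlation matrix of $\mu_C$ must be the Gram matrix of $b_1\mathbf v_{a_1},\dots,b_k\mathbf v_{a_k}$. The objective is $\E_C\E_{\mu_C}[P]$. This is a relaxation, and it can be solved to any fixed additive error in polynomial time.

\subsection{Label Cover}

A \emph{Label Cover} instance is a bipartite graph on $U\cup V$ in which all vertices of $U$ have the same degree, together with a map $p_{uv}:\Sigma_V\to\Sigma_U$ for each edge. A labeling $\ell$ satisfies the edge $uv$ if $p_{uv}(\ell(v))=\ell(u)$.

\begin{theorem}[\cite{ALMSS98,Raz98}]\label{thm:lc}
For every $\gamma>0$ there are finite sets $\Sigma_U,\Sigma_V$ for which it is \NP-hard to distinguish instances where some labeling satisfies all edges from instances where no labeling satisfies more than a $\gamma$ fraction.
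\end{theorem}

\subsection{Wang Tiles}

A \emph{tile} is a quadruple $(n,s,e,w)$ of colors for the north, south, east and west sides of a unit square. A finite set $\T$ of tiles \emph{tiles the plane} if there is a map $\Z^2\to\T$ under which adjacent sides have equal colors. By compactness, it is enough to tile a quadrant.

\begin{theorem}[\cite{Ber66,Rob71}]\label{thm:berger}
From a Turing machine and an input one can compute a tile set that tiles the plane if and only if the machine does not halt on that input. Moreover, some tile set tiles the plane but has no doubly periodic tiling.
\end{theorem}

\subsection{Products of Gaussians}

Let $g$ be a centered Gaussian vector whose covariance is a correlation matrix $\rho$. For a multilinear polynomial $F$ and a continuous $\psi:\R\to\R$ of polynomial growth, put
\[
F[\rho,\psi]=\E\big[F(\psi(g_1),\dots,\psi(g_k))\big],\qquad F[\Lambda,\psi]=\E_{\rho\sim\Lambda}F[\rho,\psi].
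\]
We write $\id$ for the identity function. Call a polynomial \emph{admissible} if it is odd and has nonnegative coefficients.

\begin{fact}\label{fact:gauss}
We have $\E[g_1g_2g_3g_4]=\rho_{12}\rho_{34}+\rho_{13}\rho_{24}+\rho_{14}\rho_{23}$. For every admissible $\varphi$ there is an odd polynomial $\psi$ such that $\E[\psi(g_1)\psi(g_2)]=\varphi(\rho_{12})$ for all $\rho$.
\end{fact}

The first statement is Wick's formula. For the second, if $\varphi(\xi)=\sum_r\varphi_r\xi^r$, take $\psi=\sum_r\sqrt{\varphi_r}\,\mathrm{He}_r$, where $\mathrm{He}_r$ are the orthonormal Hermite polynomials.

\subsection{Vanishing Distributions}

Let $P$ be even and let $\Lambda$ be a distribution on $\C(P)$. For a sequence $\mathbf i=(i_1,\dots,i_j)$ of distinct indices and $b\in\bits^j$, let $\Lambda_{\mathbf i,b}$ be the law of the $j\times j$ matrix $(b_rb_s\rho_{i_ri_s})_{r,s}$. We say that $\Lambda$ is \emph{KTW-vanishing} if for each $j\in[k]$ the signed measure
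\begin{equation}\label{eq:ktw}
\sum_{\mathbf i}\hat P(\{i_1,\dots,i_j\})\sum_b b_1\cdots b_j\,\Lambda_{\mathbf i,b}
\end{equation}
is zero. The condition of \cite{KTW14} is that such a $\Lambda$ exists. (Their measures also record first moments. Forgetting these preserves vanishing, and for even $P$ they can always be taken to be zero.)

\begin{definition}
$\Lambda$ is \emph{nonpositive} if $P^{=2}[\Lambda,\id]\le0$, and $P^{=4}[\Lambda,\psi]\le0$ for every odd polynomial $\psi$.
\end{definition}

\begin{lemma}\label{lem:vanishing}
If $P$ satisfies the Austrin--Khot condition, then some $\Lambda$ is $m$-vanishing for all $m$. Every such $\Lambda$ is KTW-vanishing. Every KTW-vanishing $\Lambda$ has $P^{=j}[\Lambda,\psi]=0$ for all $j\ge1$ and all odd polynomials $\psi$, and so is nonpositive.
\end{lemma}

\begin{proof}
For the first claim, which is stated in \cite{AK13}, take a weak limit of $m$-vanishing distributions along a sequence $m\to\infty$.

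For the second, fix $\mathbf i$ with a nonzero coefficient in \eqref{eq:ktw}. A monomial in the off-diagonal entries corresponds to a multigraph $G$ on $\{i_1,\dots,i_j\}$. Integrate it against the inner sum in \eqref{eq:ktw}. If some degree of $G$ is even, the sum over $b$ cancels. Otherwise the integral is $2^j\E_\Lambda[\rho(G)]=0$. A compactly supported signed measure with zero moments is zero.

For the third, the function $\rho\mapsto\chi_{[j]}[\rho,\psi]$ is invariant under permutations of the indices, and the sign change $b$ multiplies it by $b_1\cdots b_j$. Its integral against \eqref{eq:ktw} is therefore $j!\,2^jP^{=j}[\Lambda,\psi]$.
\end{proof}

\section{Undecidability of Symmetric Marginals}\label{sec:marginals}

A distribution on $\R^7$ has \emph{symmetric marginals} if each coordinate has the same law as its negative.

\subsection{From Tiles to Polytopes}

Let $\T\subseteq\{1,\dots,L-1\}^4$ with $L\ge2$. Put
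\[
\code(n,s,e,w)=n+Ls+L^2e+L^3w,\qquad B=2L^4,\qquad I=[1/B,1/2].
\]
For an infinite sequence of digits $d_i\in\{1,\dots,L^4-1\}$, write $\langle d_i\rangle=\sum_{i\ge1}d_iB^{-i}$. This number lies in $I$ and determines the sequence.

Name the coordinates of $\R^7$ as $(\sN,\sN',\sS,\sW,\sE,\sX,\sX')$. For $\tau=(n,s,e,w)\in\T$, let $K_\tau$ be the set of points of $I^7$ that satisfy
\begin{equation}\label{eq:tile}
B\sN=n+\sN',\quad B\sW=w+\sE,\quad B\sX=\code(\tau)+\sX',\quad \sX=\sN+L\sS+L^2\sE+L^3\sW.
\end{equation}
Let $K_0$ be the set of points of $(-I)^7$ with $\sN=\sN'=\sS$, $\sW=\sE$ and $\sX=\sX'$. These sets are rational polytopes. Let $K$ be the union of all of them.

\begin{lemma}\label{lem:tiles}
$\T$ tiles the plane if and only if some distribution on $K$ has symmetric marginals. If a finitely supported one does, then $\T$ has a doubly periodic tiling.
\end{lemma}

\begin{proof}
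Suppose that $\T$ tiles the plane. Take a uniformly random translate of one tiling by a vector in a large square, and pass to a weak limit as the square grows. This gives a random tiling whose law is translation invariant. Let $\tau_i=(n_i,s_i,e_i,w_i)$ be its tile at $(i,0)$, and set
\[
\sN=\langle n_i\rangle,\quad \sN'=\langle n_{i+1}\rangle,\quad \sS=\langle s_i\rangle,\quad \sW=\langle w_i\rangle,\quad \sE=\langle e_i\rangle,
\]
together with $\sX=\langle\code(\tau_i)\rangle$ and $\sX'=\langle\code(\tau_{i+1})\rangle$. Since $e_i=w_{i+1}$, this point lies in $K_{\tau_1}$. By horizontal invariance, $\sN',\sE,\sX'$ have the same laws as $\sN,\sW,\sX$ respectively. By vertical invariance, $\sS$ has the law of $\sN$. An equal mixture of this random point and the point $-(\sN,\sN,\sN,\sW,\sW,\sX,\sX)\in K_0$ therefore has symmetric marginals.

Conversely, take a distribution on $K$ with symmetric marginals. Let $J^+$ and $J^-$ be the parts of its support in $I^7$ and in $K_0$. The support is compact, so its projections are the supports of the marginals. Hence, in each coordinate, the projection of $J^+$ is the negative of the projection of $J^-$. In particular $J^+\ne\emptyset$. By the definition of $K_0$, the projections of $J^+$ on $\sN,\sN',\sS$ are one set $J_1$, those on $\sW,\sE$ are one set $J_2$, and those on $\sX,\sX'$ are one set $J_3$.

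By \eqref{eq:tile}, each element of $J_r$ has the form $(d+\xi)/B$ with $\xi\in J_r$. Here $d$ is a color if $r\le2$, and the code of a tile of $\T$ if $r=3$. Iterating, we see that each point of $J^+$ has expansions
\[
\sN=\langle n_i\rangle,\quad \sS=\langle s_i\rangle,\quad \sE=\langle e_i\rangle,\quad \sW=\langle w_i\rangle,\quad \sX=\langle\code(\tau_i)\rangle
\]
with colors $n_i,s_i,e_i,w_i$ and tiles $\tau_i\in\T$. Expansions are unique, so the last equation of \eqref{eq:tile} gives $\tau_i=(n_i,s_i,e_i,w_i)$, and the second gives $e_i=w_{i+1}$. Each point of $J^+$ thus describes a correctly tiled half-infinite row. It also has a \emph{successor} in $J^+$, namely a point whose $\sS$ equals its $\sN$. Stacking the rows of successive points tiles a quadrant.

If the support is finite, some sequence of successors is a cycle. Each row is eventually periodic, because the expansions of all its tails lie in the finite set $J_3$. Far enough to the right, the rows of the cycle therefore form a pattern that is periodic in both directions.
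\end{proof}

\subsection{From Polytopes to Inequalities}\label{sec:inequalities}

Let $\Omega$ be the finite set of pairs $\omega=(\tau,\zeta)$, where $\tau\in\T\cup\{0\}$ and $\zeta$ is a vertex of $K_\tau$. We regard $\zeta_1,\dots,\zeta_7$ as functions on $\Omega$, and we let $\iota_\tau$ be the indicator that the first component of $\omega$ is $\tau$. For a distribution $\pi$ on $\Omega$, write $\pi(f)$ for the mean of $f$. Call $\pi$ \emph{pure} if $\pi(\iota_\tau)=1$ for some $\tau$. For a distribution $\Pi$ over pure $\pi$, define
\[
\beta(\Pi)=\max_{j\in[7]}\ \sup_{r\text{ odd}}\ \Big|\E_{\pi\sim\Pi}[\pi(\zeta_j)^r]\Big|.
\]
The continuous map $\pi\mapsto\pi(\zeta)$ takes the compact set of pure distributions onto $K$, so it has a Borel right inverse. By Lemma~\ref{lem:tiles},
\begin{equation}\label{eq:beta}
\text{if $\T$ tiles the plane, then $\beta(\Pi)=0$ for some $\Pi$.}
\end{equation}

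A rounding algorithm only supplies inequalities, so we now express purity and symmetry by inequalities. Let $C(\xi)=\sum_iC_i\xi^i$ be the product of $\xi-2^{-r}$ over $r=1,3,\dots,27$. For each $j\in[7]$, interpolate a rational polynomial $A_j(\xi)=\sum_iA_{j,i}\xi^i$ such that, for these $r$, the value $A_j(2^{-r})$ is $1$ if $r=4j-3$, is $-1$ if $r=4j-1$, and is $0$ otherwise.

Let $\mathcal L$ be the following finite list of triples $(\lambda,f,f')$, each made of a rational number and two rational functions $\Omega\to[-1,1]$:
\begin{itemize}
\item $(1,\iota_\tau,\iota_{\tau'})$ for all $\tau\ne\tau'$;
\item $(A_{j,i}C_{i'},\,2^{-i},\,2^{-i'}\zeta_j)$ for all $j,i,i'$, where $2^{-i}$ denotes a constant function.
\end{itemize}
For an admissible $\varphi(\xi)=\sum_r\varphi_r\xi^r$, define
\begin{align}
\Phi(\pi,\varphi)&=\sum_{(\lambda,f,f')\in\mathcal L}\lambda\,\varphi(\pi(f))\,\varphi(\pi(f'))\nonumber\\
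&=\sum_{\tau\ne\tau'}\varphi(\pi(\iota_\tau))\varphi(\pi(\iota_{\tau'}))
+\sum_{j=1}^7\Big(\sum_r\varphi_rA_j(2^{-r})\Big)\Big(\sum_r\varphi_rC(2^{-r})\pi(\zeta_j)^r\Big).\label{eq:Phi}
\end{align}

\begin{lemma}\label{lem:inequalities}
$\Phi(\pi,\id)\ge0$ for every $\pi$. If a random $\pi$ satisfies $\E[\Phi(\pi,\varphi)]\le0$ for all admissible $\varphi$, then $\pi$ is almost surely pure and $\pi(\zeta)$ has symmetric marginals.
\end{lemma}

\begin{proof}
Since $C(1/2)=0$, we have $\Phi(\pi,\id)=\sum_{\tau\neq\tau'}\pi(\iota_\tau)\pi(\iota_{\tau'})$. This is nonnegative, and is zero only for pure $\pi$. So the random $\pi$ is almost surely pure, and the first sum in \eqref{eq:Phi} is then zero for every $\varphi$.

Take $\varphi(\xi)=\xi^r+\eta\xi^s$, where $r\le27$ and $s\ge29$ are odd and $\eta>0$. The hypothesis becomes
\[
\eta\,C(2^{-s})\sum_j\big(A_j(2^{-r})+\eta A_j(2^{-s})\big)\E[\pi(\zeta_j)^s]\le0.
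\]
Divide by $\eta$ and let $\eta\to0$. As $C(2^{-s})\ne0$, the two choices $r=4j-3$ and $r=4j-1$ give $\E[\pi(\zeta_j)^s]=0$. By the Weierstrass theorem, every continuous odd function on $I\cup(-I)$ is a uniform limit of functions $\xi^{29}p(\xi^2)$ with $p$ a polynomial. So every such function of $\pi(\zeta_j)$ has mean zero, and $\pi(\zeta_j)$ is symmetric.
\end{proof}

\section{The Predicate}\label{sec:predicate}

\subsection{A Relation and a Quartic Form}\label{sec:RQ}

We want each number $\pi(f)$ to appear as the correlation of two bits. Choose an even integer $D>0$ such that $D(1+f(\omega))/2$ is an integer for every $\omega$ and every function $f$ occurring in $\mathcal L$. Let $\mathcal F$ be the set of all functions $t:\Omega\times[D]\to\bits$. Call $t$ \emph{balanced} if $\sum_dt(\omega,d)=0$ for every $\omega$.

For $f$ occurring in $\mathcal L$, let $t_f(\omega,d)$ be $1$ if $d\le D(1+f(\omega))/2$ and $-1$ otherwise. Its average over $d$ is $f(\omega)$. Swapping two opposite values $\theta(\omega,d),\theta(\omega,d')$ of a balanced function $\theta$ keeps it balanced and changes it by $\pm2(1_{(\omega,d)}-1_{(\omega,d')})$. So the balanced functions span all functions whose sum over $d$ is zero for each $\omega$. We can therefore compute rationals $\alpha_{f,\theta}$ with
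\begin{equation}\label{eq:span}
f(\omega)=t_f(\omega,d)-\sum_{\theta\text{ balanced}}\alpha_{f,\theta}\,\theta(\omega,d)\qquad\text{for all }\omega,d.
\end{equation}

We define a Boolean string $x$ whose coordinates are arranged in disjoint pairs.
\begin{itemize}
\item For each $s\in\{1,2\}$ and $t\in\mathcal F$ there is a \emph{visible} pair. The product of its two bits is denoted $y_{s,t}$.
\item Let $\mathcal E$ consist of all two-element sets of visible coordinates, except the visible pairs whose $t$ is not balanced. For each $e\in\mathcal E$ there is a \emph{hidden} pair. The product of its two bits is denoted $y_e$.
\end{itemize}
Let $R$ be the set of $x$ for which there are $\omega\in\Omega$ and $d_1,d_2\in[D]$ such that
\[
y_{s,t}=t(\omega,d_s)\ \text{ for all }s,t,\qquad y_e=\chi_e(x)\ \text{ for all }e\in\mathcal E.
\]
Then $R=-R$, and each $x\in R$ determines its $\omega$. By \eqref{eq:span}, the polynomial $Y_{s,f}=y_{s,t_f}-\sum_\theta\alpha_{f,\theta}y_{s,\theta}$ equals $f(\omega)$ on $R$. Define
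\[
Q_0=\sum_{(\lambda,f,f')\in\mathcal L}\lambda\,Y_{1,f}Y_{2,f'}=\sum_{t,t'}q_{t,t'}\,y_{1,t}\,y_{2,t'},\qquad
Q=Q_0+\Gamma\sum_{e\in\mathcal E}\chi_e(x)\,y_e,
\]
where $\Gamma=1+\sum_{t,t'}|q_{t,t'}|$. Both are multilinear and homogeneous of degree four in $x$. The second part of $Q$ will force the correlations indexed by $\mathcal E$ to be zero.

\begin{lemma}\label{lem:RQ}
Let $\Lambda$ be a distribution on $\C(R)$ with $Q[\Lambda,\psi]\le0$ for all odd polynomials $\psi$. Then some distribution on $K$ has symmetric marginals. If $\Lambda$ has finite support, so does this distribution.
\end{lemma}

\begin{proof}
Let $\rho$ be the correlation matrix of a distribution $\mu$ on $R$. Let $m_{s,t}=\E_\mu[y_{s,t}]$, which is an entry of $\rho$, and let $\pi_\rho$ be the law of $\omega$ under $\mu$. Since $\mathcal F$ contains the $\pm1$-valued indicator of each $\omega$, the law $\pi_\rho$ is an affine function of $\rho$.

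We first take $\psi=\id$. Let $e=\{a,b\}\in\mathcal E$ have hidden pair $\{i,j\}$. On $R$ we have $x_ax_bx_ix_j=1$, so $\rho_{ab}=\rho_{ij}$, $\rho_{ai}=\rho_{bj}$ and $\rho_{aj}=\rho_{bi}$. By Fact~\ref{fact:gauss},
\[
H_e:=(\chi_ey_e)[\rho,\id]=\rho_{ab}^2+\rho_{ai}^2+\rho_{aj}^2.
\]
Put $H=\sum_eH_e$. If $y_{1,t}=x_ax_{a'}$ and $y_{2,t'}=x_bx_{b'}$, then
\[
(y_{1,t}y_{2,t'})[\rho,\id]=m_{1,t}m_{2,t'}+\rho_{ab}\rho_{a'b'}+\rho_{ab'}\rho_{a'b}.
\]
The last two terms involve four distinct members of $\mathcal E$, so their sum is at most $H$ in absolute value. Moreover
\[
\sum_{t,t'}q_{t,t'}m_{1,t}m_{2,t'}=\sum_{(\lambda,f,f')\in\mathcal L}\lambda\,\E_\mu[Y_{1,f}]\,\E_\mu[Y_{2,f'}]=\Phi(\pi_\rho,\id)\ge0.
\]
Therefore $Q[\rho,\id]\ge-(\Gamma-1)H+\Gamma H=H$. The hypothesis now gives $H=0$ for $\Lambda$-almost every $\rho$.

Fix such a $\rho$. Then $m_{s,\theta}=0$ for balanced $\theta$, and hence $m_{s,t_f}=\E_\mu[Y_{s,f}]=\pi_\rho(f)$. Given an admissible $\varphi$, take $\psi$ from Fact~\ref{fact:gauss}. The four Gaussians of a monomial $\chi_ey_e$ are independent, so that monomial contributes $0$ to $Q[\rho,\psi]$. In a monomial $y_{1,t}y_{2,t'}$, the two pairs of Gaussians are independent of each other. Using $\varphi(m_{s,\theta})=0$, we get
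\[
Q[\rho,\psi]=\sum_{t,t'}q_{t,t'}\varphi(m_{1,t})\varphi(m_{2,t'})
=\sum_{(\lambda,f,f')\in\mathcal L}\lambda\,\varphi(m_{1,t_f})\varphi(m_{2,t_{f'}})=\Phi(\pi_\rho,\varphi).
\]
So Lemma~\ref{lem:inequalities} applies to $\pi_\rho$ with $\rho\sim\Lambda$, and the law of $\pi_\rho(\zeta)$ is the required distribution.
\end{proof}

\subsection{Merging the Relation and the Form}\label{sec:merge}

In this subsection $R$ is any nonempty set of Boolean strings $x$ with $R=-R$, and $Q$ is any rational multilinear form of degree four in $x$.

Add a string $w$ of twelve bits, arranged in six pairs with products $c=(c_1,\dots,c_6)$. Let $Z=c_1+\dots+c_6$ and $c^*=(1,1,1,-1,-1,-1)$. Define
\[
h(c)=\begin{cases}0&\text{if }Z\le0,\\3&\text{if }Z=2,\\1&\text{if }Z\ge4,\end{cases}
\qquad
h_*(c)=-c_4c_5c_6\prod_{i=1}^3\frac{1+c_i}2-c_1c_2c_3\prod_{i=4}^6\frac{1+c_i}2.
\]
Let $M_0$ be the least common denominator of the coefficients of $Q$, let $M=2+M_0\max_x|Q(x)|$, and set
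\[
F(w,x)=h(c)\big(M+M_0Q(x)\big)+h_*(c)\,1_R(x).
\]
If $Z>0$, the first term is at least $2$ and the second is at least $-2$. If $Z\le0$, then $F=1$ when $c=\pm c^*$ and $x\in R$, and $F=0$ otherwise. So $F$ takes nonnegative integer values.

Let $l$ be the least integer with $2^l\ge\max F$. Add a string $z$ made of $l$ blocks of six bits. Let $\nu(z)\in\{0,\dots,2^l-1\}$ be the number whose $i$'th binary digit is $0$ exactly when the $i$'th block has product $1$. Define
\[
P_{R,Q}(w,x,z)=1\iff\nu(z)<F(w,x).
\]
This predicate is even and non-constant. The predicate $P_\T$ of Theorem~\ref{thm:main} is $P_{R,Q}$ for the pair $(R,Q)$ of Section~\ref{sec:RQ}. Every step of its construction is effective.

\begin{lemma}\label{lem:merge}
Let $P=P_{R,Q}$.
\begin{enumerate}
\item There are $\kappa,\kappa'>0$ such that $P^{=2}=\kappa'Z$, $P^{=4}=\kappa Q$, and $\E_{w,z}[P(w,x,z)]=\hat P(\emptyset)+\kappa Q(x)$.
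\item $P$ accepts every input with $c=\pm c^*$, $x\in R$ and $\nu(z)=0$.
\item Let $\Lambda$ be a distribution on $\C(P)$ with $P^{=2}[\Lambda,\id]\le0$. Then for almost every $\rho$, the $x$-block of $\rho$ lies in $\C(R)$, and $P^{=2}[\rho,\psi]=0$ for every odd $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The values $Z=2,4,6$ occur at $15,6,1$ points $c$ respectively. Hence
\[
\sum_ch(c)=52,\qquad\sum_ch(c)Z=120,\qquad\sum_ch(c)(Z^2-6)=-90+60+30=0.
\]
Since $h$ is symmetric and $Z^2-6=2\sum_{i<j}c_ic_j$, it follows that $h$ is $\frac{13}{16}+\frac5{16}Z$ plus terms of degree at least three in $c$. All terms of $h_*$ have degree at least three in $c$. Degree three in $c$ is degree six in $w$.

The predicate depends on $z$ only through the block products, so each of its monomials that involves $z$ has degree at least six. The remaining monomials are those of $\E_z[P]=2^{-l}F$. This proves item 1, with $\kappa=13M_0/2^{l+4}$ and $\kappa'=5M/2^{l+4}$. Item 2 holds because $F=1$ on those inputs.

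For item 3, let $\rho$ be the correlation matrix of a distribution $\mu$ on $P^{-1}(1)$. Every accepted input has $Z\ge0$, so $P^{=2}[\rho,\id]=\kappa'\E_\mu[Z]\ge0$. By hypothesis, equality holds for almost every $\rho$. In that case $Z=0$ on the support of $\mu$, so $x\in R$ and $c=\pm c^*$ there. The first three pairs of $w$ then have a common correlation $m$, and the last three have correlation $-m$. For odd $\psi$, the quantity $\E[\psi(g_1)\psi(g_2)]$ is an odd function of $\rho_{12}$. The six terms of $Z[\rho,\psi]$ therefore cancel.
\end{proof}

\begin{proposition}\label{prop:decode}
If $P_\T$ has a nonpositive distribution, then $\T$ tiles the plane. If it has a finitely supported one, then $\T$ has a doubly periodic tiling.
\end{proposition}

\begin{proof}
By items 1 and 3 of Lemma~\ref{lem:merge}, the law of the $x$-block satisfies the hypothesis of Lemma~\ref{lem:RQ}. Now apply Lemma~\ref{lem:tiles}.
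\end{proof}

\section{Algorithm}\label{sec:algorithm}

We show that a predicate $P_{R,Q}$ with no nonpositive distribution is approximable.

\subsection{The Rounding Algorithm}

Let $\clip(\xi)=\max(-1,\min(1,\xi))$. Let $\Psi$ be the countable set of functions $\eta\cdot\clip(p(\xi))$, where $\eta\in(0,1]$ is rational and $p$ is an odd rational polynomial. Figure~\ref{fig:round} shows how to round an SDP solution with $\psi\in\Psi$.

\begin{figure}[ht]
\framebox{\parbox{0.95\textwidth}{
\begin{enumerate}
\item Draw a standard Gaussian vector $\mathbf g$.
\item Set the variables independently, giving $x_a\in\bits$ the mean $\psi(\langle\mathbf g,\mathbf v_a\rangle)$.
\end{enumerate}}}
\caption{Rounding with $\psi$}\label{fig:round}
\end{figure}

Let $\Lambda$ be the law of the correlation matrix of $\mu_C$ for a random constraint $C$. The function $\psi$ is odd and the variables of a constraint are distinct, so the rounded assignment has expected value $P[\Lambda,\psi]$. We call $\Adv(\Lambda,\psi)=P[\Lambda,\psi]-\hat P(\emptyset)$ the \emph{advantage}.

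\begin{lemma}\label{lem:compact}
Suppose that for every distribution $\Lambda$ on $\C(P)$ some $\psi\in\Psi$ has $\Adv(\Lambda,\psi)>0$. Then there are $\delta>0$ and a finite set $\Psi_0\subseteq\Psi$ such that, on every SDP solution of value at least $1-\delta$, some $\psi\in\Psi_0$ has advantage at least $\delta$. The same holds with $|\Adv|$ in place of $\Adv$ in both hypothesis and conclusion.
\end{lemma}

\begin{proof}
Enumerate $\Psi$ as $\psi_1,\psi_2,\dots$. If the conclusion fails, then for every $n$ there is an SDP solution of value at least $1-1/n$ on which $\psi_1,\dots,\psi_n$ all have advantage below $1/n$. For each of these solutions, the law of $\mu_C$ is a distribution on a fixed compact simplex. Take a weak limit along a subsequence. Under the limit, $\E_\mu[P]$ has mean $1$, so $\mu$ is almost surely supported on $P^{-1}(1)$. Its correlation matrix thus has a law $\Lambda$ on $\C(P)$.

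Each map $\rho\mapsto P[\rho,\psi_i]$ is continuous, as one sees by writing $g=\rho^{1/2}g_0$ with $g_0$ standard and using bounded convergence. Hence $\Adv(\Lambda,\psi_i)\le0$ for all $i$, a contradiction. The proof for $|\Adv|$ is the same.
\end{proof}

\subsection{Isolating the Low Degrees}

\begin{lemma}\label{lem:scale}
Let $P=P_{R,Q}$ and let $\Lambda$ be a distribution on $\C(P)$. If $\Adv(\Lambda,\psi)\le0$ for all $\psi\in\Psi$, then $\Lambda$ is nonpositive. If $\Adv(\Lambda,\psi)=0$ for all $\psi\in\Psi$, then in addition $P^{=4}[\Lambda,\id]=0$.
\end{lemma}

\begin{proof}
For an odd rational polynomial $p$, the functions $n\clip(p/n)$ converge to $p$ and are dominated by $|p|$. Dominated convergence gives
\begin{equation}\label{eq:unclip}
\lim_{n\to\infty}n^jP^{=j}[\Lambda,\clip(p/n)]=P^{=j}[\Lambda,p].
\end{equation}
Since $P$ is even, for $\psi\in\Psi$ and rational $\eta\to0^+$ we have
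\[
\Adv(\Lambda,\eta\psi)=\eta^2P^{=2}[\Lambda,\psi]+\eta^4P^{=4}[\Lambda,\psi]+O(\eta^6).
\]
So $P^{=2}[\Lambda,\psi]\le0$ on $\Psi$, and \eqref{eq:unclip} gives $P^{=2}[\Lambda,\id]\le0$. By item 3 of Lemma~\ref{lem:merge}, the $\eta^2$ term is then exactly zero. Hence $P^{=4}[\Lambda,\psi]\le0$ on $\Psi$, with equality under the second hypothesis. This extends to odd rational polynomials by \eqref{eq:unclip}, and to all odd polynomials by continuity in the coefficients.
\end{proof}

\begin{proposition}\label{prop:algorithm}
If $P=P_{R,Q}$ has no nonpositive distribution, then $P$ is approximable.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:scale}, Lemma~\ref{lem:compact} applies and gives $\delta$ and $\Psi_0$. Solve the SDP to within $\delta/2$ and round it with each member of $\Psi_0$. Output the best among these assignments and a uniformly random one. If the instance has value at least $1-\delta/2$, the output has expected value at least $\hat P(\emptyset)+\delta$. Otherwise the random assignment achieves the ratio $\hat P(\emptyset)/(1-\delta/2)$. For $\epsilon<\delta/2$, testing whether the computed SDP value is at least $1-\delta$ solves the distinguishing problem deterministically.
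\end{proof}

\section{Hardness}\label{sec:hardness}

Throughout this section $P=P_\T$, and $k$ is its arity. Split each block of $z$ into three pairs. From now on the pairs of $w$ and $z$ also count as hidden, so each coordinate of $P$ belongs to one visible or hidden pair. By item 1 of Lemma~\ref{lem:merge}, the monomials of $P$ that contain only visible coordinates sum to
\begin{equation}\label{eq:visible}
\hat P(\emptyset)+\kappa\sum_{t,t'}q_{t,t'}\,y_{1,t}\,y_{2,t'}.
\end{equation}

\subsection{The Test Distribution}

For a pure $\pi$, let $\mu_\pi$ be the distribution of Figure~\ref{fig:mu}. It is supported on $P^{-1}(1)$ by item 2 of Lemma~\ref{lem:merge}. Let $m_t(\pi)$ be the mean of $y_{s,t}$ under $\mu_\pi$, which does not depend on $s$. Then $m_{t_f}(\pi)=\pi(f)$, and $m_\theta(\pi)=0$ for balanced $\theta$.

\begin{figure}[ht]
\framebox{\parbox{0.95\textwidth}{
\begin{enumerate}
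\item Draw $\omega\sim\pi$ and uniform $d_1,d_2\in[D]$, independently. Set each visible pair independently and uniformly subject to $y_{s,t}=t(\omega,d_s)$.
\item Give each hidden pair a \emph{target} in $\bits$. The pair of $e\in\mathcal E$ gets $\chi_e(x)$. The six pairs of $w$ get $c^*$ or $-c^*$ with equal probability. The three pairs in each block of $z$ get uniform signs conditioned on having product $1$.
\item Set each hidden pair independently and uniformly subject to its product being its target.
\end{enumerate}}}
\caption{The distribution $\mu_\pi$}\label{fig:mu}
\end{figure}

\begin{lemma}\label{lem:mu}
For every pure $\pi$, each target has mean zero. If $q_{t,t'}\ne0$, then $y_{1,t}$ and $y_{2,t'}$ are independent under $\mu_\pi$. In that case, for every distribution $\Pi$ over pure $\pi$ and all odd $r,r'$,
\begin{equation}\label{eq:moments}
\Big|\E_{\pi\sim\Pi}\big[m_t(\pi)^r\,m_{t'}(\pi)^{r'}\big]\Big|\le\beta(\Pi).
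\end{equation}
\end{lemma}

\begin{proof}
The targets in $w$ and $z$ are clearly unbiased. A set $e\in\mathcal E$ either is the visible pair of a balanced function or meets two different visible pairs. In both cases $\chi_e(x)$ is unbiased.

If $q_{t,t'}\ne0$, then one of the following holds:
\begin{enumerate}
\item[(a)] $t$ or $t'$ is balanced;
\item[(b)] $t=t_f$ and $t'=t_{f'}$, with $(f,f')=(\iota_\tau,\iota_{\tau'})$ and $\tau\ne\tau'$;
\item[(c)] $t=t_f$ and $t'=t_{f'}$, with $(f,f')=(2^{-i},2^{-i'}\zeta_j)$.
\end{enumerate}
Given $\omega$, the bits $t(\omega,d_1)$ and $t'(\omega,d_2)$ are independent. In each case at least one of their conditional means is constant on the support of $\pi$; in case (b) this is because $\pi$ is pure. So the two bits are uncorrelated, and hence independent. In cases (a) and (b) we have $m_t(\pi)m_{t'}(\pi)=0$. In case (c), the left side of \eqref{eq:moments} is $2^{-ir-i'r'}|\E[\pi(\zeta_j)^{r'}]|$.
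\end{proof}

\begin{proposition}\label{prop:vanishing}
If $\beta(\Pi)=0$, then the law of the correlation matrix of $\mu_\pi$, for $\pi\sim\Pi$, is $m$-vanishing for every $m$.
\end{proposition}

\begin{proof}
Under $\mu_\pi$, coordinates in different pairs are uncorrelated, because the pair that is set later has a fresh uniform sign. The two coordinates of a hidden pair are uncorrelated by Lemma~\ref{lem:mu}. Let $G$ have odd degrees and vertex set $S\ne\emptyset$, with $\hat P(S)\neq0$. If $S$ contains a hidden coordinate, an edge at that coordinate makes $\rho(G)=0$. Otherwise, by \eqref{eq:visible}, $S$ consists of two visible pairs with $q_{t,t'}\ne0$. Then either an edge joins the two pairs and $\rho(G)=0$, or $\rho(G)=m_t(\pi)^rm_{t'}(\pi)^{r'}$ with $r,r'$ odd. Now use \eqref{eq:moments}.
\end{proof}

\subsection{Hardness Reduction}

\begin{proposition}\label{prop:hardness}
Let $\Pi$ be a distribution over pure $\pi$ and let $\epsilon>0$. It is \NP-hard to distinguish instances of $\MaxPartCSP(P)$ of value at least $1-\epsilon$ from those of value at most $\hat P(\emptyset)+2^k\beta(\Pi)+\epsilon$.
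\end{proposition}

We reduce from Label Cover with soundness $\gamma$, using a noise rate $\eta\in(0,1/2)$. For a visible coordinate $i$, layer $i$ holds a table $f_{i,u}:\bits^{\Sigma_U}\to\bits$ for each $u\in U$. For a hidden coordinate $i$, it holds a table $f_{i,v}:\bits^{\Sigma_V}\to\bits$ for each $v\in V$. The entries of a table at $X$ and $-X$ are the two literals of one variable, so all tables are odd functions. The constraints are the checks made by the verifier of Figure~\ref{fig:verifier}. They form a partite instance.

\begin{figure}[ht]
\framebox{\parbox{0.95\textwidth}{
\begin{enumerate}
\item Draw $\pi\sim\Pi$ and a uniform $u\in U$, independently.
\item Run steps 1 and 2 of Figure~\ref{fig:mu} independently for each label in $\Sigma_U$. This gives a string $X_i\in\bits^{\Sigma_U}$ for each visible $i$, and a string $\sigma_{ii'}\in\bits^{\Sigma_U}$ of targets for each hidden pair $\{i,i'\}$. For visible $i$, read $a_i=f_{i,u}(X_i)$.
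\item Do the following independently for each hidden pair $\{i,i'\}$. Draw a neighbor $v$ of $u$ and a string $X_i\in\bits^{\Sigma_V}$, both uniformly. Set $X_{i'}(b)=X_i(b)\,\sigma_{ii'}(p_{uv}(b))$ for $b\in\Sigma_V$, and then negate each entry of $X_{i'}$ independently with probability $\eta$. Read $a_i=f_{i,v}(X_i)$ and $a_{i'}=f_{i',v}(X_{i'})$.
\item Accept if $P(a_1,\dots,a_k)=1$.
\end{enumerate}}}
\caption{The verifier}\label{fig:verifier}
\end{figure}

\subsubsection{Completeness}

Let $\ell$ satisfy all edges, and let each table return the entry of its input at the label of its vertex. With probability at least $1-k\eta$, the noise changes none of the entries returned. Each hidden pair of answers then multiplies to its target at the label $\ell(u)$. So $a$ lies in the support of $\mu_\pi$, and the verifier accepts.

\subsubsection{Soundness}

Fix arbitrary odd tables. The verifier accepts with probability $\sum_S\hat P(S)\E[\chi_S(a)]$.

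\begin{lemma}\label{lem:visible}
If $S\ne\emptyset$ contains only visible coordinates and $\hat P(S)\ne0$, then $|\E[\chi_S(a)]|\le\beta(\Pi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:visible}, $S$ consists of the pair $\{i,i'\}$ of some $y_{1,t}$ and the pair $\{j,j'\}$ of some $y_{2,t'}$, where $q_{t,t'}\ne0$. Condition on $u$ and $\pi$. By Lemma~\ref{lem:mu}, the four strings $X_i$, $X_j$, $X_iX_{i'}$ and $X_jX_{j'}$ are independent. Each has independent entries, with means $0$, $0$, $m_t(\pi)$ and $m_{t'}(\pi)$ respectively. The conditional mean of $\chi_S(a)$ is therefore
\[
\sum_{A,A'\subseteq\Sigma_U}\hat f_{i,u}(A)\hat f_{i',u}(A)\,\hat f_{j,u}(A')\hat f_{j',u}(A')\;m_t(\pi)^{|A|}\,m_{t'}(\pi)^{|A'|}.
\]
Only sets of odd size contribute. The products of Fourier coefficients do not depend on $\pi$, and by Cauchy--Schwarz their absolute values sum to at most $1$. Average over $\pi$ and apply \eqref{eq:moments}.
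\end{proof}

The next lemma adapts the decoding argument of \cite{Has01}.

\begin{lemma}\label{lem:hidden}
Suppose that no labeling satisfies more than a $\gamma$ fraction of the edges. If $S$ contains a hidden coordinate, then $|\E[\chi_S(a)]|\le(\gamma/(4\eta))^{1/4}$.
\end{lemma}

\begin{proof}
Let $\{i,i'\}$ be a hidden pair that meets $S$, and write $\sigma=\sigma_{ii'}$. Given steps 1 and 2 of the verifier, $(a_i,a_{i'})$ is independent of all other answers. Each of $X_i$ and $X_{i'}$ is conditionally uniform and the tables are odd. So if $S$ contains only one of $i,i'$, then $\E[\chi_S(a)]=0$.

Suppose that $S$ contains both. For $A\subseteq\Sigma_V$, let $\odd_{uv}(A)$ be the set of labels in $\Sigma_U$ that have an odd number of preimages in $A$ under $p_{uv}$. The conditional mean of $a_ia_{i'}$ is
\[
G_u(\sigma)=\E_v\sum_{A\subseteq\Sigma_V}\hat f_{i,v}(A)\hat f_{i',v}(A)(1-2\eta)^{|A|}\chi_{\odd_{uv}(A)}(\sigma).
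\]
The Fourier coefficients of $G_u$ are supported on sets of odd size, and their absolute values sum to at most $1$. Choose a set $T_u$ of odd size that maximizes $|\hat G_u(T_u)|$. Given $u$, the string $\sigma$ is uniform by Lemma~\ref{lem:mu}. Hence
\[
\E[\chi_S(a)]^2\le\E_{u,\sigma}[G_u(\sigma)^2]=\E_u\sum_T\hat G_u(T)^2\le\E_u|\hat G_u(T_u)|.
\]
By Cauchy--Schwarz and the bound $(1-2\eta)^{2r}\le e^{-4\eta r}\le1/(4\eta r)$,
\[
\Big(\E_u|\hat G_u(T_u)|\Big)^2\le\frac1{4\eta}\,\E_{u,v}\sum_{A:\,\odd_{uv}(A)=T_u}\frac{\hat f_{i,v}(A)^2}{|A|}.
\]
Label $u$ by any element of $T_u$. Label $v$ by drawing $A$ with probability $\hat f_{i,v}(A)^2$ and taking a uniform element of $A$. If $\odd_{uv}(A)=T_u$, then $A$ contains a preimage of the label of $u$. So the expectation on the right is at most the expected fraction of satisfied edges, which is at most $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hardness}]
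Choose $\eta$ with $k\eta\le\epsilon/2$, and then $\gamma$ with $2^k(\gamma/(4\eta))^{1/4}\le\epsilon/2$. The completeness analysis and the two lemmas give the stated bounds with $\epsilon/2$ in place of $\epsilon$. Apart from the choice of vertices, the random bits that determine the queries follow a fixed distribution on a finite set, which does not depend on the Label Cover instance. Replace it by a rational distribution within total variation distance $\epsilon/2$. Listing all outcomes with multiplicity then gives an unweighted instance in polynomial time, and Theorem~\ref{thm:lc} completes the proof.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Undecidability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\T$ tiles the plane, take $\Pi$ from \eqref{eq:beta} and apply Propositions~\ref{prop:vanishing} and~\ref{prop:hardness}. If it does not, then $P_\T$ has no nonpositive distribution by Proposition~\ref{prop:decode}. So $P_\T$ violates the Austrin--Khot condition by Lemma~\ref{lem:vanishing}, and it is approximable by Proposition~\ref{prop:algorithm}.
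\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
The Austrin--Khot condition is in $\Pi^0_1$ by \cite[Proposition 3.1]{AK13}. It is $\Pi^0_1$-hard by Theorems~\ref{thm:main} and~\ref{thm:berger}. By Theorem~\ref{thm:main}, Lemma~\ref{lem:vanishing} and Proposition~\ref{prop:decode}, $P_\T$ has a KTW-vanishing distribution exactly when $\T$ tiles the plane. If $\Pclass\ne\NP$, then $P_\T$ is resistant in all three senses when $\T$ tiles the plane, and in none of them otherwise.
\end{proof}

\subsection{Rates and Supports}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
For item 2, let $\T$ tile the plane but have no doubly periodic tiling. Then $P_\T$ satisfies the Austrin--Khot condition. A finitely supported vanishing distribution of either kind would be nonpositive by Lemma~\ref{lem:vanishing}, contrary to Proposition~\ref{prop:decode}.

For item 1, call $\Pi$ \emph{rational} if it has finitely many atoms and these and their weights are rational. We always have $|\pi(\zeta_j)|\le1/2$. So for a given rational $\theta>0$, whether $\beta(\Pi)<\theta$ depends only on the finitely many moments of order $r$ with $2^{-r}\ge\theta$. This inequality is therefore decidable for rational $\Pi$. If the tile set tiles the plane, some rational $\Pi$ satisfies it, by \eqref{eq:beta} and the weak density of rational distributions.

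By Kleene's recursion theorem there is a machine $\mathsf M$ that has access to its own description and behaves as follows. Let $\T_n$ be the tile set that Theorem~\ref{thm:berger} assigns to $\mathsf M$ and the input $n$. Let $P_n=P_{\T_n}$, and let $k_n$ be the larger of $n$ and the arity of $P_n$. On input $n\geq1$, the machine
\begin{enumerate}
\item computes $m_n=\max\{f(k):k\le k_{n+1}\}$;
\item decides whether $P_n$ has an $m_n$-vanishing distribution, and loops forever if it has none;
\item searches for a rational $\Pi$ for $\T_n$ with $2^{k_n}\beta(\Pi)<1/(2m_n)$, and halts when it finds one.
\end{enumerate}
If $\mathsf M$ did not halt on $n$, then $\T_n$ would tile the plane, both steps 2 and 3 would succeed, and $\mathsf M$ would halt. So $\mathsf M$ halts on every $n$, and no $\T_n$ tiles the plane. By Theorem~\ref{thm:main}, $P_n$ is approximable and violates the Austrin--Khot condition.

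Because $\mathsf M$ halts, steps 2 and 3 do succeed. Thus $P_n$ has an $m_n$-vanishing distribution. Proposition~\ref{prop:hardness}, with a small $\epsilon$, shows that $\MaxPartCSP(P_n)$ is \NP-hard to approximate within $\hat P_n(\emptyset)+1/m_n$. Given $k\ge k_1$, take the largest $n$ with $k_n\le k$. Then $k<k_{n+1}$, so $f(k)\le m_n$, and $P_n$ is the required predicate.
\end{proof}

\subsection{Separations}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
In Section~\ref{sec:merge}, let $R$ consist of the two constant strings. Let $P_1$ be the predicate obtained from $Q_1=-x_1x_2x_3x_4$ on four bits. Let $P_2$ be the one obtained from $Q_2=x_1x_2x_3x_4-x_5x_6x_7x_8$ on eight bits. They have $l=4$ and $l=5$, so their arities are $12+4+24=40$ and $12+8+30=50$.

\emph{Hardness.} Use the verifier of Figure~\ref{fig:verifier} for the hidden pairs in $w$ and $z$, whose targets do not involve $\pi$. Fill the $x$-coordinates independently with a uniformly random sequence of distinct variables from a pool of $n$ new variables. Setting the whole pool to $1$ gives completeness $1-k\eta$, by item 2 of Lemma~\ref{lem:merge}. The proof of Lemma~\ref{lem:hidden} applies without change to every $S$ that meets $w$ or $z$. So in the soundness case, item 1 of Lemma~\ref{lem:merge} shows that every assignment has value within $2^k(\gamma/(4\eta))^{1/4}$ of
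\[
\hat P_j(\emptyset)+\kappa\,\E[Q_j(x)].
\]
If the pool has average value $m$, comparison with sampling with replacement gives $\E[Q_1(x)]\le-m^4+12/n\le12/n$. Taking $n$ large, we see that $P_1$ is approximation resistant. By symmetry $\E[Q_2(x)]=0$, so $P_2$ is strongly approximation resistant.

\emph{$P_1$ is not strongly resistant.} Suppose that a distribution $\Lambda$ on $\C(P_1)$ has $\Adv(\Lambda,\psi)=0$ for all $\psi\in\Psi$. By Lemma~\ref{lem:scale}, it is nonpositive and $P_1^{=4}[\Lambda,\id]=0$. By item 3 of Lemma~\ref{lem:merge}, the $x$-block of $\rho$ is almost surely the all-ones matrix. This gives $P_1^{=4}[\Lambda,\id]=-3\kappa$, a contradiction. So Lemma~\ref{lem:compact} applies with $|\Adv|$. Every instance of SDP value at least $1-\delta$ then has an assignment whose value differs from $\hat P_1(\emptyset)$ by at least $\delta$. Hence the SDP solves the strong distinguishing problem for small $\epsilon$.

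\emph{$P_2$ is not resistant on partite instances.} On these instances we may round each layer with its own function from $\Psi$, which contains the zero function. Lemma~\ref{lem:compact} holds for such tuples of functions, with the same proof. It therefore suffices to find a tuple with positive advantage for each $\Lambda$ on $\C(P_2)$.

If $P_2^{=2}[\Lambda,\id]>0$, some pair of $w$ has positive mean correlation. Use $\clip(\xi/n)$ on its two layers and $0$ on all others. As in \eqref{eq:unclip}, the advantage is positive for large $n$. Otherwise the $x$-block is almost surely the all-ones matrix, by item 3 of Lemma~\ref{lem:merge}. Use $\clip$ on the layers of $x_1,\dots,x_4$ and $0$ on all others. The advantage is then $\kappa\,\E[\clip(g_1)^4]>0$. So the SDP solves the partite distinguishing problem for small $\epsilon$.
\end{proof}

\end{document}
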